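\documentclass[12pt]{article}

\usepackage{amsmath, amssymb, amsfonts}

\newcommand{\oR}{{\mathbb R}}
\newcommand{\oC}{{\mathbb C}}
\newcommand{\oV}{{\mathbb V}}
\newcommand{\oW}{{\mathbb W}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\rot}{{\sf r}}

\begin{document}
\sloppy

\title{ANGULAR MOMENTUM, THE BISOGNANO--WICHMANN PROPERTY, AND NONLOCAL
BORCHERS CLASSES OF LOCAL NETS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{center}
{\bf Abstract}
\end{center}

We give two necessary and sufficient conditions for a Poincar\'e covariant
net of local algebras in four dimensions to have the Bisognano--Wichmann
property. The first is that the states created from the vacuum by local
operators have, at bounded energy, an exponentially decreasing distribution
of angular momentum. It yields {\it PCT} and spin-statistics theorems which
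assume neither fields, nor particles, nor modular covariance. The second,
for nets of observables, is that the net admit finite-component covariant
fields with a fundamental length. These fields commute asymptotically with
each other and with the net, and they determine the wedge algebras. Thus the
Bisognano--Wichmann theorem has a converse in the nonlocal Borchers class.
The link between the two conditions is a holomorphic action of the complex
Lorentz group on bounded local operators.

\section{Introduction}

Jost's proof of the {\it PCT} theorem~\cite{SW} depends on the fields having
finitely many components, because this is what brings the complex Lorentz
group into play. It depends much less on locality. Soloviev~\cite{S} has
shown that the theorem and the theory of Borchers classes survive for fields
with arbitrary high-energy behavior if local commutativity is replaced by
asymptotic commutativity. At the end of~\cite{S} he asks how this scheme is
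related to the derivations of {\it PCT} in algebraic quantum field theory.

In the algebraic theory locality is exact, but there are no fields whose
components could be counted. The known derivations rest on the
Bisognano--Wichmann property, which says that the modular group of a wedge
algebra is the group of boosts preserving the wedge. It implies {\it PCT}
and the spin-statistics relation~\cite{GL}. It does not follow from the
basic axioms, as infinite-component fields show~\cite{St,OT}. It has been
proved for nets generated by finite-component Wightman fields~\cite{BW}, for
conformal nets~\cite{BGL}, for asymptotically complete
theories~\cite{Mu,DM}, and under a condition on the representation of the
Poincar\'e group~\cite{Mo}. Borchers characterized wedge duality by the
analytic continuability of boosts, and the Bisognano--Wichmann property by
an additional reality condition on this continuation~\cite{B98,BY}. One
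would like a characterization in terms of measurable quantities.

Our first main result, Theorem 2, provides one. A classical system of radius
$r$ and energy $E$ cannot carry an angular momentum greater than $rE$. We
show that the Bisognano--Wichmann property is equivalent to a quantum version
of this bound. It implies that angular momenta much larger than $rE$ are
exponentially improbable, with constants independent of the theory.
Conversely, it follows from an exponential decrease at any fixed rate,
however small.

Our second main result, Theorem 3, answers the question of~\cite{S}. A net of
observables has the Bisognano--Wichmann property exactly when its nonlocal
Borchers class contains sufficiently many finite-component fields with a
fundamental length. The two approaches to {\it PCT} therefore rest on the
same hypothesis. Earlier constructions of fields from nets concern fields
with polynomial energy bounds~\cite{FH}, or use phase space
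conditions~\cite{Bo} or conformal symmetry~\cite{FJ,HT}. They lead to
pointlike fields, which ours need not be, but we make none of these
assumptions.

Section 2 fixes the framework and contains two lemmas on analytic
continuation. In Section 3, we let the complex Lorentz group act on local
operators. The angular momentum criterion and the {\it PCT} and
spin-statistics theorems are proved in Section 4. Section 5 shows what
remains of locality after a complex Lorentz transformation. In Section 6, we
construct the fields and prove the converse of the Bisognano--Wichmann
theorem. In Section 7, the wedge algebras are recovered from the fields.
Section 8 discusses the scope of the results.

\section{Local nets and two lemmas on analytic \\ continuation}

We write $e=(1,0,0,0)$, denote the open forward cone by $\oV_+$, and set
$$
O_r=\{x:\ |x^0|+|{\bf x}|<r\},\qquad W=\{x:\ x^1>|x^0|\}.
$$
The group $G=SL(2,\oC)$ is regarded as a real Lie group. The boosts
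preserving $W$ are $b(\theta)=\exp(\theta\sigma_1/2)$, so that
$b(\theta)e=(\cosh\theta,\sinh\theta,0,0)$. The rotations about the $k$-th
axis are $\rot_k(\varphi)=\exp(i\varphi\sigma_k/2)$. The complexification of
$G$ is the simply connected group $G_\oC=SL(2,\oC)\times SL(2,\oC)$, in which
$G$ consists of the pairs $(\Lambda,\bar\Lambda)$. The conjugation of $G_\oC$
that fixes $G$ is denoted by $g\mapsto\bar g$. It preserves the compact
subgroup $G_u=SU(2)\times SU(2)$. A holomorphic function on $G_\oC$ is
determined by its restriction to $G$ or to $G_u$. Note that $b(2\pi i)$ is
the element $-1$ of $G$, i.e., the rotation through $2\pi$.

By a {\it net} we mean an isotonous family of von Neumann algebras $\cA(O)$
on a Hilbert space $\cH$, indexed by open double cones, with the following
properties. Elements of these algebras are called local operators.

1. A strongly continuous unitary representation $U$ of $\oR^4\rtimes G$ acts
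covariantly on the algebras, and the translations $U(x)=e^{iP\cdot x}$ have
spectrum in $\overline\oV_+$.

2. There is an invariant unit vector $\Omega$, unique up to a phase, and the
vectors $A\Omega$ with $A$ local are dense in $\cH$.

3. There is a unitary involution $\Gamma$ which commutes with $U$, fixes
$\Omega$, and normalizes each $\cA(O)$. An operator has parity
$\epsilon\in\{0,1\}$ if $\Gamma A\Gamma=(-1)^\epsilon A$. Spacelike separated
operators of parities $\epsilon,\epsilon'$ satisfy
$AA'=(-1)^{\epsilon\epsilon'}A'A$.

No relation between $\Gamma$ and $U(-1)$ is assumed. If $\Gamma=1$, we speak
of a {\it net of observables}. We put $A(x)=U(x)AU(-x)$ and
$\alpha_\Lambda(A)=U(\Lambda)AU(\Lambda)^{-1}$. The boost generator $K$ and
the angular momentum $L$ are defined by $U(b(\theta))=e^{i\theta K}$ and
$U(\rot_3(\varphi))=e^{i\varphi L}$. The spectral projection of $H=P^0$ for
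$[0,E]$ is $P_E$, and $D=\bigcup_E P_E\cH$. The word {\it form} always means
a sesquilinear form on $D$. Recall that $U(z)$ is a contraction for
${\rm Im}\,z\in\overline\oV_+$ and that $U(i\tau e)=e^{-\tau H}$.

The algebra of a wedge is generated by those of the double cones inside it.
By the Reeh--Schlieder argument and property 3, $\Omega$ is cyclic and
separating for $\cM=\cA(W)$. Let $S=J\Delta^{1/2}$ be the closure of the map
$X\Omega\mapsto X^*\Omega$, $X\in\cM$, and write $\Delta=e^{-2\pi K_0}$. We
need three facts from modular theory. First, a unitary operator that fixes
$\Omega$ and normalizes $\cM$ commutes with $\Delta$ and $J$. This applies to
$\Gamma$ and $e^{i\theta K}$. Second, Borchers' theorem~\cite{B92} gives
$$
e^{i\theta K_0}U(x)e^{-i\theta K_0}=U(b(\theta)x),\qquad
JU(x)J=U(-x^0,-x^1,x^2,x^3).
\eqno{(1)}
$$
Third, by Takesaki's theorem~\cite{T}, a von Neumann subalgebra of $\cM$
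which is invariant under the modular group and has $\Omega$ as a cyclic
vector is all of $\cM$. The same holds for $\cM'$.

{\bf Definition 1}. The net has the {\it Bisognano--Wichmann property} if
$K_0=K$.

In the next two lemmas, functions take values in $\cH$ or $B(\cH)$ and are
weakly continuous. The first is a form of Bernstein's theorem on separate
analyticity. We recall its proof because the coefficients appearing in it are
used again in Section 5.

{\bf Lemma 1}. {\it Let $F$ be defined on $[-\rho,\rho]^n$. Suppose that in
each variable, the others being fixed, it extends holomorphically to the disc
$|t_i|<q\rho$ with norm at most $1$. If $q\ge 4^n$, then $F$ extends
holomorphically to a neighborhood of the polydisc $\max|t_i|\le\rho$, with
norm at most $7^n$.}

{\it Proof.} Let $c_\nu$, $\nu\in{\mathbb Z}^n$, be the Fourier coefficients
of $F(\rho\cos u_1,\dots,\rho\cos u_n)$. Since $|\cos u|\le e^{|{\rm
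Im}\,u|}$, we can shift the contour in the variable with the largest
$|\nu_i|$ by any amount less than $\ln q$. With $p_k$ the Chebyshev
polynomials, this gives
$$
F(t)=\sum_\nu c_\nu\prod_{i=1}^n p_{|\nu_i|}(t_i/\rho),\qquad
\|c_\nu\|\le q^{-\max|\nu_i|}.
\eqno{(2)}
$$
Hence $\|c_\nu\|\le 4^{-\sum|\nu_i|}$. In a neighborhood of the closed unit
disc we have $|p_k|\le 3^k$, and $\sum_{k\in{\mathbb Z}}(3/4)^{|k|}=7$. This
proves the lemma.

{\bf Lemma 2}. {\it Let $X_1,\dots,X_6$ be a basis of the Lie algebra of $G$
and let $F$ be a function on $G$. Suppose that each function $t\mapsto
F(\Lambda e^{tX_l}\Lambda')$ has an entire extension, bounded uniformly when
$(t,\Lambda,\Lambda')$ ranges over a compact subset of $\oC\times G\times G$.
Then $F$ extends to a holomorphic function on $G_\oC$.}

{\it Proof.} Let ${\cal E}$ be the space of functions $f$ on $G$ such that
$f(e^{t_1X_{l_1}}\cdots e^{t_nX_{l_n}})$ extends to an entire function on
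$\oC^n$ for every finite sequence $l_1,\dots,l_n$. Lemma 1, with $\rho$
arbitrary, shows that $F\in{\cal E}$. Every $\Lambda\in G$ is such a product
with real parameters. For $s\in\oC$ we can therefore define
$(Q_l(s)f)(\Lambda)$ by continuing $f(\Lambda e^{sX_l})$. The $Q_l(s)$ are
one-parameter groups of linear maps of ${\cal E}$, and
$(Q_{l_1}(s_1)\cdots Q_{l_n}(s_n)f)(\Lambda)$ is the entire extension of
$f(\Lambda e^{s_1X_{l_1}}\cdots e^{s_nX_{l_n}})$.

The map $\pi(s)=e^{s_1X_1}\cdots e^{s_6X_6}$ gives holomorphic coordinates
near the identity of $G_\oC$. Put $Q(\pi(s))=Q_1(s_1)\cdots Q_6(s_6)$ there.
The relation $Q(g)Q(g')=Q(gg')$ holds for real $g,g'$ near the identity, and
so for complex ones by the identity theorem. A local homomorphism of a simply
connected Lie group into an arbitrary group extends to a
homomorphism~\cite{C}. Thus $Q$ is defined on all of $G_\oC$, and
$Q(e^{sX_l})=Q_l(s)$. The function $g\mapsto(Q(g)F)(1)$ agrees with $F$ on
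$G$. It is holomorphic near any point $g_0$, because its value at $\pi(s)g_0$
is $(Q_1(s_1)\cdots Q_6(s_6)f)(1)$ with $f=Q(g_0)F\in{\cal E}$. The lemma is
proved.

Below, $\pi_N(t)$, $t\in\oC^{6N}$, denotes the product of $N$ factors $\pi$
with independent arguments. Since $G_\oC$ is connected, each of its compact
subsets lies in the image of the closed unit polydisc under some $\pi_N$.

\section{Complex Lorentz transformations of local \\ operators}

We start with a property of the modular group which holds in every net. Part
(i) uses an interpolation argument familiar from the theory of modular
inclusions, see~\cite{AZ,LW}. Related comparisons of modular and energy
damping were made in~\cite{BDL}.

{\bf Lemma 3}. {\it Let $A\in\cA(O_r)$ have parity $\epsilon$.

{\rm (i)} Let $a=(0,R,0,0)$ with $R\ge r$, and let $T_\pm=U(\pm a)AU(\pm a)$.
Then $T_\pm(\theta)=e^{i\theta K_0}T_\pm e^{-i\theta K_0}$ extends to a weakly
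continuous function on the strip $0\le\pm{\rm Im}\,\theta\le\pi$, holomorphic
in its interior and bounded by $\|A\|$.

{\rm (ii)} For $\tau>r$, the function
$$
F_A(\theta)=e^{-\tau H}e^{i\theta K_0}Ae^{-i\theta K_0}e^{-\tau H}
\eqno{(3)}
$$
extends holomorphically to the vertical strip $|{\rm
Re}\,\theta|<\ln(\tau/r)$. There it is bounded by $\|A\|$ and satisfies}
$$
F_A(\theta+2\pi i)=(-1)^\epsilon F_A(\theta),\qquad
F_A(i\pi)\Omega=e^{-\tau H}JA^*\Omega .
\eqno{(4)}
$$

{\it Proof.} Let $T'_\pm=U(\pm a)A^*U(\pm a)$ and $\hat
A=JA^*\Gamma^\epsilon J$. The region $O_r+a$ lies in $W$ and is spacelike to
$W+2a$. For $X\in\cM$, the vector $T_+X\Omega=A(a)X(2a)\Omega$ therefore
belongs to $\cM\Omega$, and
$$
ST_+X\Omega=X^*(2a)A^*(a)\Omega=A^*(a)\Gamma^\epsilon X^*(2a)\Omega
=T'_+\Gamma^\epsilon SX\Omega .
$$
It follows that $T_+$ preserves the domain of $\Delta^{1/2}$. On this domain,
by (1),
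$$
\Delta^{1/2}T_+=U(-a)\hat AU(-a)\,\Delta^{1/2}.
$$
Between vectors with compact $K_0$-spectrum, the matrix elements of
$T_+(\theta)$ are entire and bounded on horizontal strips. For real $\theta$,
the last formula gives
$T_+(\theta+i\pi)=e^{i\theta K_0}U(-a)\hat AU(-a)e^{-i\theta K_0}$. The
three-lines theorem now proves (i) for $T_+$.

For $T_-$ we use the commutant, whose Tomita operator is
$S^*=J\Delta^{-1/2}$. Let $X\in\cM'$. Both $A(-a)\Gamma^\epsilon$ and
$X(-2a)$ belong to $\cM'$. Moreover, $X(-2a)$ commutes with $\cA(O_r-a)$,
because $O_r-a\subset W-2a$. Hence
$$
S^*T_-\Gamma^\epsilon X\Omega=X^*(-2a)\Gamma^\epsilon A^*(-a)\Omega
=(-1)^\epsilon T'_-S^*X\Omega .
$$
The same argument proves (i) for $T_-$ and gives
$T_-(\theta-i\pi)=(-1)^\epsilon e^{i\theta K_0}U(a)\hat AU(a)e^{-i\theta
K_0}$.

Now take $R=r$. By (1), for real $\theta$ and either sign,
$$
F_A(\theta)=U(i\tau e\mp b(\theta)a)\,T_\pm(\theta)\,U(i\tau e\mp b(\theta)a).
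\eqno{(5)}
$$
We have ${\rm Im}\,b(u+i\beta)a=r\sin\beta\; b(u)e$. The outer factors are
thus holomorphic contractions as long as $re^{|u|}<\tau$. Formula (5)
continues $F_A$ to $|{\rm Im}\,\theta|\le\pi$. For real $\theta$, the value
$F_A(\theta+i\pi)$ is (3) with $\hat A$ in place of $A$, and
$F_A(\theta-i\pi)$ is $(-1)^\epsilon$ times this value. We extend $F_A$ by
the first relation in (4). The pieces join holomorphically by Morera's
theorem, and (ii) follows.

{\bf Theorem 1}. {\it Suppose that the net has the Bisognano--Wichmann
property. For every local operator $A$ there are forms $A^g$, $g\in G_\oC$,
such that $P_EA^gP_E$ is a holomorphic operator function on $G_\oC$ for each
$E$, and $A^\Lambda=\alpha_\Lambda(A)$ for $\Lambda\in G$. For every compact
set $\cC\subset G_\oC$ there are constants $c$ and $C$, depending only on
$\cC$, such that}
$$
\|e^{-\tau H}A^ge^{-\tau H}\|\le C\|A\|\qquad
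(A\in\cA(O_r),\quad g\in\cC,\quad \tau\ge cr).
\eqno{(6)}
$$

{\it Proof.} We may assume that $A$ has definite parity. Let
$\Lambda,\Lambda'$ range over a compact subset of $G$. There is $\gamma\ge1$
such that $\Lambda'O_r\subset O_{\gamma r}$ and
$\Lambda^{-1}e-e/\gamma\in\oV_+$. Then $e^{-\tau H}U(\Lambda)$ is a
contraction times $e^{-\tau H/\gamma}$. Since $K_0=K$, Lemma 3 applied to
$\alpha_{\Lambda'}(A)$ shows that
$$
\theta\mapsto e^{-\tau H}\alpha_{\Lambda b(\theta)\Lambda'}(A)\,e^{-\tau H}
$$
is holomorphic and bounded by $\|A\|$ for $|{\rm
Re}\,\theta|<\ln(\tau/\gamma^2r)$.

The conjugates of the generator of $b$ span an ideal of the Lie algebra of
$G$, which is simple. We can therefore choose the basis $X_l$ among them. As
$\tau$ is arbitrary, $P_E\alpha_\Lambda(A)P_E$ satisfies the hypothesis of
Lemma 2. Its extensions for different $E$ are compatible and define $A^g$.
We have also proved the following assertion.

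\begin{quote}
$(*)$ Given $N$ and $q>1$, there is $c(N,q)$ such that for $\tau\ge c(N,q)r$
the function $e^{-\tau H}\alpha_{\pi_N(t)}(A)e^{-\tau H}$ on $[-1,1]^{6N}$
extends in each variable to the disc $|t_i|<q$, with norm at most $\|A\|$.
\end{quote}

Take $q=4^{6N}$ and apply Lemma 1. On $D$, the resulting extension coincides
with $e^{-\tau H}A^{\pi_N(t)}e^{-\tau H}$. For $N$ large enough this gives
(6) and completes the proof.

By the identity theorem, for $\Lambda\in G$ and $g\in G_\oC$ we have
$$
U(\Lambda)A^gU(\Lambda)^{-1}=A^{\Lambda g},\qquad
(\alpha_\Lambda(A))^g=A^{g\Lambda},\qquad (A^g)^*=(A^*)^{\bar g}.
\eqno{(7)}
$$

\section{The angular momentum criterion and the \\ PCT theorem}

{\bf Theorem 2}. {\it For any net, the following conditions are equivalent.

{\rm (a)} The net has the Bisognano--Wichmann property.

{\rm (b)} There is $\lambda>0$ such that $P_EA\Omega$ lies in the domain of
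$e^{\lambda|L|}$ for every local operator $A$ and every $E<\infty$.

{\rm (c)} For every $\lambda>0$ there are constants $c_\lambda$, $C_\lambda$
such that
$$
\|e^{\lambda|L|}e^{-c_\lambda rH}A\Omega\|\le C_\lambda\|A\|\qquad
(r>0,\quad A\in\cA(O_r)).
\eqno{(8)}
$$
The constants can be chosen independent of the net. If these conditions hold,
then $U(-1)=\Gamma$, i.e., the connection between spin and statistics is
normal. Moreover, there is an antiunitary operator $\Theta$ which fixes
$\Omega$, commutes with $U(\Lambda)$ for $\Lambda\in G$, and satisfies
$$
\Theta U(x)\Theta^{-1}=U(-x),\qquad \Theta\cA(W_1)\Theta^{-1}=\cA(-W_1)
$$
for every wedge $W_1$.}

{\it Proof.} Assume (a). The function $P_EA^{\rot_3(\varphi)}\Omega$ is an
entire extension of $e^{i\varphi L}P_EA\Omega$. By the spectral theorem, it
equals $e^{\mp\lambda L}P_EA\Omega$ at $\varphi=\pm i\lambda$. Applying (6)
with $\cC=\{\rot_3(\pm i\lambda)\}$ and letting $E\to\infty$, we obtain (c).
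Clearly (c) implies (b). We derive (a) from (b) in three steps. Fix a local
operator $A$ of parity $\epsilon$ and put $F_E(\Lambda)=P_EU(\Lambda)A\Omega$.

{\it Rotations.} By the closed graph theorem, the map $B\mapsto
e^{\lambda|L|}P_EB\Omega$ is bounded on each $\cA(O_r)$. If
$\Lambda,\Lambda'$ range over a compact set, then for a suitable $E'$
$$
F_E(\Lambda\,\rot_3(\varphi)\Lambda')=
P_EU(\Lambda)\,e^{i\varphi L}P_{E'}\,\alpha_{\Lambda'}(A)\Omega .
$$
This function is holomorphic and uniformly bounded in the strip $|{\rm
Im}\,\varphi|<\lambda$. The bound depends on the compact set, but the width
of the strip does not.

{\it Null rotations.} For $w\in\oC$, let $n(w)\in G$ be the upper triangular
matrix with unit diagonal and off-diagonal entry $w$. For real $\varphi$ we
have $\rot_3(\varphi)n(w)\rot_3(-\varphi)=n(e^{i\varphi}w)$, and so
$$
\rot_3(\varphi)\,n(w)\,\rot_3(-2\varphi)\,n(-w)\,\rot_3(\varphi)
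=n(2iw\sin\varphi).
\eqno{(9)}
$$
By the first step and Lemma 1, the function
$$
F_E\bigl(\Lambda\,\rot_3(\varphi_1)n(w)\rot_3(\varphi_2)n(-w)
\rot_3(\varphi_3)\Lambda'\bigr)
$$
is holomorphic for $\max|\varphi_i|\le\lambda/64$, whatever $w$ is. Take
$2iw=\mu>0$, substitute $(\varphi,-2\varphi,\varphi)$, and use
$s=\mu\sin\varphi$ as the variable. By (9), $s\mapsto F_E(\Lambda
n(s)\Lambda')$ extends holomorphically from real $s$ to the disc
$|s|<\mu\lambda'$, where $\lambda'>0$ depends only on $\lambda$. The extension
is bounded uniformly for $\Lambda,\Lambda'$ in compact sets. Since $\mu$ is
arbitrary, it is entire.

The conjugates of the generator of $n(s)$ also span the Lie algebra. By Lemma
2, $F_E$ extends holomorphically to $G_\oC$. In particular, $P_Ee^{i\theta
K}A\Omega$ has the entire extension $F_E(b(\theta))$. Since $b(2\pi i)=-1$,
$$
F_E(b(\theta+2\pi i))=U(-1)F_E(b(\theta)).
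\eqno{(10)}
$$

{\it Comparison with the modular group.} As in~\cite{B98,BY}, consider
$Z(\theta)=e^{i\theta K}e^{-i\theta K_0}$. It is a unitary group, and by (1)
it commutes with translations. For real $\theta_1,\theta_2$ in a bounded set
and $E'$ large enough,
$$
P_Ee^{i\theta_1K}e^{i\theta_2K_0}A\Omega
=P_Ee^{i\theta_2K_0}P_{E'}e^{i\theta_1K}A\Omega
=P_Ee^{i\theta_1K}P_{E'}e^{i\theta_2K_0}A\Omega .
$$
The second expression is entire and $4\pi i$-periodic in $\theta_1$ by (10).
The third is entire and $4\pi i$-periodic in $\theta_2$ by Lemma 3. By Lemma
1, the function is entire on $\oC^2$, and it has these periods. Putting
$\theta_1=-\theta_2=\theta$, we obtain an entire $4\pi i$-periodic extension
$y(\theta)$ of $Z(\theta)P_EA\Omega$. For real $u$ we have
$y(\theta+u)=Z(u)y(\theta)$, so $\|y(\theta)\|$ depends only on ${\rm
Im}\,\theta$. Hence $y$ is bounded, and therefore constant. The vectors
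$P_EA\Omega$ are total, so $Z(\theta)=1$. This proves (a).

Now that $K=K_0$, comparison of (10) with (4) gives
$U(-1)A\Omega=(-1)^\epsilon A\Omega$. Thus $U(-1)=\Gamma$.

The existence of $\Theta$ is a known consequence of modular
covariance~\cite{GL}, but here it can be seen directly. The element
$\iota=\rot_1(\pi)b(i\pi)=(-1,1)$ is central in $G_\oC$. Let
$\Theta_0=U(\rot_1(\pi))J$. By (4) and (7),
$P_E\Theta_0A^*\Omega=P_EA^\iota\Omega$. Since $\iota$ is central, (7) shows
that $\Theta_0$ commutes with $U(\Lambda)$. By (1) it reverses translations,
and it maps $\cM$ onto $\cM'$. Let $\Upsilon=(1+i\Gamma)/(1+i)$. Property 3
gives $\Upsilon\cA(-W)\Upsilon^{-1}\subset\cM'$, and Takesaki's theorem turns
this into an equality. Hence $\Theta=\Upsilon^{-1}\Theta_0$ maps $\cA(W)$ onto
$\cA(-W)$. All other wedges are Poincar\'e transforms of $W$, so the theorem
is proved.

If $\Pi_m$ is the projection onto the eigenspace $L=m$, then (8) gives
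$$
\|\Pi_mP_EA\Omega\|\le C_\lambda\|A\|\,e^{c_\lambda rE-\lambda|m|}.
$$
This is the quantum version of the bound $|L|\le rE$ mentioned in the
Introduction. Condition (c) can also be compared with the nuclearity
condition of Buchholz and Wichmann~\cite{BuW} for the maps $A\mapsto
e^{-\beta H}A\Omega$. It involves the Gibbs factor $e^{-\beta(H\pm\omega L)}$
of a rotating system, with $\beta\omega=\lambda$, and asks only for
boundedness.

\section{Commutation relations after a complex \\ Lorentz transformation}

From now on we consider nets of observables. The forms $A^g$ can be
multiplied only if their arguments are separated by a finite imaginary
distance. Their commutativity must therefore be expressed by analytic
continuation across a gap, as is usual in theories with a fundamental
length~\cite{BN,S2}. We use three lengths subject to $0<4\tau<\ell<\delta/4$,
and the Euclidean norm in $\oC^4$.

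{\bf Definition 2}. Let $X$ and $Y$ be forms such that $e^{-\tau H}Xe^{-\tau
H}$ and $e^{-\tau H}Ye^{-\tau H}$ are bounded, and let $x\in\oR^4$. We say
that $X$ {\it commutes with $Y$ at $x$ with bound $C$} if there is a
holomorphic operator function in the ball $|z-x|<\ell$, of norm at most $C$,
which equals
$$
\begin{array}{ll}
e^{-\delta H}\,YX(z)\,e^{-\delta H}&\quad\mbox{for }\
{\rm Im}\,z\in2\tau e+\oV_+,\\[2pt]
e^{-\delta H}X(z)Y\,e^{-\delta H}&\quad\mbox{for }\
-{\rm Im}\,z\in2\tau e+\oV_+ .
\end{array}
\eqno{(11)}
$$
Both products make sense, because each form is flanked by factors $e^{-\tau
H}$.

{\bf Lemma 4}. {\it Assume the Bisognano--Wichmann property and let
$\cC\subset G_\oC$ be compact. There are ratios $\tau/r$, $\ell/r$,
$\delta/r$ and a constant $C$, depending only on $\cC$, with the following
property. For $A\in\cA(O_r)$ and $g\in\cC$, the form $A^g$ commutes at $x$,
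with bound $C\|A\|\|B\|$,

{\rm (i)} with every $B\in\cA(O_\delta+x)'$;

{\rm (ii)} with $B^{g'}$ for $B\in\cA(O_r)$ and $g'\in\cC$, provided $|{\bf
x}|\ge|x^0|+\delta$.}

{\it Proof.} We may assume that $\cC$ is the image of the closed unit
polydisc under $\pi_N$ and that $\|A\|=\|B\|=1$. Take $\tau=cr$ as in (6).
For real $t=(t',t'')\in[-1,1]^n$, $n=12N$, put
$X=\alpha_{\pi_N(t')}(A)$. Put $Y=B$ in case (i) and
$Y=\alpha_{\pi_N(t'')}(B)$ in case (ii). If $\delta/r$ is large, all these
Lorentz transformations map $O_r$ into $O_{\delta/4}$. Then $X(z)$ commutes
with $Y$ for real $z\in x+O_{\delta/2}$.

Since $X$ and $Y$ are bounded, the two products (11) are defined, with norm
at most 1, for all $z$ with $\pm{\rm Im}\,z\in\overline\oV_+\cap O_\delta$.
We apply the edge-of-the-wedge theorem~\cite{R}, in which the domain of the
extension depends only on the geometry and the supremum norm is preserved.
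It gives a common holomorphic extension $\Phi(t;z)$, of norm at most 1, to
the ball $|z-x|<2\ell$. Here $\ell=\kappa\delta$ with an absolute constant
$\kappa\le1/8$.

Let $\Sigma$ be the ball $|z-x-i\ell e|<\ell/4$. For $z\in\Sigma$ we have
${\rm Im}\,z-\ell e/2\in\oV_+$. Thus $\Phi(t;z)$ is the first of the products
(11), and in it both $X$ and $Y$ are flanked by $e^{-\ell H/4}$. Fix $q$ and
take $\delta/r$ so large that $\ell/4\ge c(N,q)r$ and $\ell>4\tau$. By $(*)$
and (2), the coefficients $c_\nu(z)$ of $\Phi(\,\cdot\,;z)$ satisfy
$\|c_\nu(z)\|\le q^{-\max|\nu_i|}$ on $\Sigma$. They are also holomorphic and
bounded by 1 in the whole ball $|z-x|<2\ell$. The two-constants theorem,
applied on the complex lines through the center of $\Sigma$, gives
$$
\|c_\nu(z)\|\le q^{-\omega\max|\nu_i|}\qquad(|z-x|\le\ell)
\eqno{(12)}
$$
with an absolute constant $\omega>0$.

Choose $q=4^{n/\omega}$. As in Lemma 1, the series (2) then converges for
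$\max|t_i|\le1$ and $|z-x|<\ell$ to a holomorphic function bounded by $7^n$.
When $\pm{\rm Im}\,z\in2\tau e+\oV_+$, the products (11) formed with
$A^{\pi_N(t')}$ and with $B$ or $B^{\pi_N(t'')}$ are holomorphic in $t$ by
Theorem 1. They agree with the sum of the series for real $t$, and hence
throughout the polydisc. This proves the lemma.

\section{The converse of the Bisognano--Wichmann \\ theorem}

Let $V$ be an algebraic direct sum of finite-dimensional complex
representations of the Lorentz group $G/\{\pm1\}$, with an invariant
conjugation $v\mapsto v^*$. The action extends holomorphically to $G_\oC$. We
have $(gv)^*=\bar gv^*$, and $b(2\pi i)$ acts trivially.

{\bf Definition 3}. A {\it system of covariant fields with a fundamental
length} for the net $\cA$ is a family of forms $\phi_v$, linear in $v\in V$,
which has the following properties for some lengths $\tau,\ell,\delta$.

F1. $U(\Lambda)\phi_vU(\Lambda)^{-1}=\phi_{\Lambda v}$ and
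$\phi_v^*=\phi_{v^*}$.

F2. The operators $e^{-\tau H}\phi_ve^{-\tau H}$ are bounded, and the vectors
$e^{-\tau H}\phi_v\Omega$ are dense in $\cH$.

F3. $\phi_v$ commutes with $\phi_w$ at every $x$ with $|{\bf
x}|\ge|x^0|+\delta$, with a bound independent of $x$.

F4. $\phi_v$ commutes at $x$ with every $B\in\cA(O_\delta+x)'$, with bound
$C_v\|B\|$.

We first check that these are nonlocal fields in the sense of~\cite{S}.
There the test functions belong to the space $S^0$ of Fourier transforms of
smooth functions of compact support. Asymptotic commutativity means that the
matrix elements of the commutator are carried by the cone
$\overline\oW=\{(x,x'):(x-x')^2\ge0\}$. This holds if they extend
continuously to the entire functions with finite norms
$$
\sup_z|f(z)|\,(1+|{\rm Re}\,z|)^N
e^{-k|{\rm Im}\,z|-k\,{\rm dist}({\rm Re}\,z,\,{\cal U})}\qquad(N=0,1,\dots),
$$
for each $k>0$ and each open cone ${\cal U}\supset\overline\oW\setminus\{0\}$.

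{\bf Lemma 5}. {\it The fields $\phi_v(f)=\int f(x)\phi_v(x)\,{\rm d}x$,
$f\in S^0(\oR^4)$, are operators leaving $D$ invariant. They satisfy the
Wightman axioms with locality replaced by asymptotic commutativity, and they
commute asymptotically with $B(x)$ for every local operator $B$.}

{\it Proof.} The form $\phi_v(f)$ transfers a bounded amount of energy. So
$\phi_v(f)P_E=P_{E'}\phi_v(f)P_E$ for some $E'$, and this is a bounded
operator depending continuously on $f$. Covariance, hermiticity, and
cyclicity of $\Omega$ follow from F1 and F2.

Let $f\in S^0(\oR^8)$ and take matrix elements between vectors in $D$. The
value of $\phi_w(x')\phi_v(x)$ on $f$ is an integral over real $x'$ and over
${\rm Im}\,x=3\tau e$. For the opposite order, the contour is ${\rm
Im}\,x=-3\tau e$. In both cases $f$ is multiplied by a bounded function. Fix
$x'$ and ${\bf x}$, and put $\zeta=x^0-x^{\prime0}$. By F3, the two functions
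have a common holomorphic extension, uniformly bounded, to the rectangle
$$
|{\rm Re}\,\zeta|\le|{\bf x}-{\bf x}'|-\delta,\qquad|{\rm Im}\,\zeta|\le3\tau,
$$
whenever it is nonempty. In the commutator, Cauchy's theorem lets us replace
the horizontal sides of this rectangle by its vertical sides. The commutator
is then represented by an integral bounded by
$$
C\sup\{(1+|z|)^9|f(z)|:\ |{\rm Im}\,z|\le3\tau,\ \
{\rm dist}({\rm Re}\,z,\overline\oW)\le\delta\}.
\eqno{(13)}
$$
This integral provides the required extension. For a local operator $B$ we
use F4 in place of F3 and enlarge $\delta$ in the rectangle by the size of
the localization region. The lemma is proved.

The next lemma turns commutativity into an identity between well-defined
products.

{\bf Lemma 6}. {\it Let $a=(0,R,0,0)$, $R\ge\delta$, and
$\pi/4\le\beta\le\pi/2$. Let $Y(\theta)$ be forms such that $e^{-\tau
H}Y(\theta)e^{-\tau H}$ is an entire operator function and
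$Y(\theta+u)=\alpha_{b(u)}(Y(\theta))$ for real $u$. Suppose that each
$\phi_v$ commutes with $Y(\theta)$ at $a$, with a bound locally uniform in
$\theta$. Let $\Xi(\theta)$ be vectors such that $e^{3RH}\Xi(\theta)$ is
holomorphic near the segment $[-i\beta,i\beta]$ and
$\Xi(\theta+u)=e^{iuK}\Xi(\theta)$ for small real $u$. Put
$$
\begin{array}{l}
h_+(\theta)=\langle\Omega,\,Y(\theta)\,\phi_{b(\theta)v}(b(\theta)a)\,
\Xi(\theta)\rangle,\\[2pt]
h_-(\theta)=\langle\Omega,\,\phi_{b(\theta)v}(b(\theta)a)\,Y(\theta)\,
\Xi(\theta)\rangle .
\end{array}
\eqno{(14)}
$$
Then $h_+(i\beta)=h_-(-i\beta)$.}

{\it Proof.} We have $b(is)a=(iR\sin s,R\cos s,0,0)$. Hence $h_\pm$ is
holomorphic near the part of the segment where $\pm R\sin s>2\tau$. By F1 and
the invariance of $\Omega$, it does not change under small real shifts of
$\theta$, so it is constant.

The function that joins the products (11) for $\phi_{b(\theta)v}$ and
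$Y(\theta)$ is locally bounded in $(\theta,z)$, because $b(\theta)v$ stays in
a finite-dimensional space. It is holomorphic in $z$, and for $z$ in an open
set it is holomorphic in $\theta$. By the theorems of Vitali and Morera, it
is jointly holomorphic. For $|s|\le4\tau/R$ we have
$|b(is)a-a|\le4\tau<\ell$, while $R\sin(4\tau/R)>2\tau$. Substituting
$z=b(\theta)a$, we thus obtain a function holomorphic near this middle part
of the segment and equal to $h_\pm$ near its ends. So the two constants
coincide.

{\bf Theorem 3}. {\it Let $\cA$ be a net of observables such that $\Omega$ is
cyclic for $\cA(O_r)$ for some $r$. Then $\cA$ has the Bisognano--Wichmann
property if and only if it has a system of covariant fields with a
fundamental length. In that case, for every such $r$, the system can be
chosen so that $\tau,\ell,\delta$ are universal multiples of $r$ and each
$A\in\cA(O_r)$ has an expansion
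$$
A=\sum_{j=1}^\infty\phi_{v_j},\qquad
\sum_{j=1}^\infty\|e^{-\tau H}\phi_{v_j}e^{-\tau H}\|<\infty.
\eqno{(15)}
$$
}

{\it Proof.} Assume the Bisognano--Wichmann property. By Theorem 2,
$U(-1)=1$, so $A^{-g}=A^g$. We extract finite-dimensional covariants by
averaging over $G_u$. This idea goes back to the work of Bros, Epstein, and
Glaser on Wightman functions~\cite{BEG}.

Let $V_0$ be the span of the matrix elements of those finite-dimensional
holomorphic representations of $G_\oC$ that are trivial on $-1\in G$. It
carries the action $(g\chi)(k)=\chi(g^{-1}k)$ and the conjugation
$\chi^*(k)=\overline{\chi(\bar k)}$. Put $V=V_0\otimes\cA(O_r)$, where the
group acts on the first factor only and $(\chi\otimes A)^*=\chi^*\otimes
A^*$. Define
$$
\phi_{\chi\otimes A}=\int_{G_u}\chi(k)A^k\,{\rm d}k .
\eqno{(16)}
$$
For a holomorphic function $f$ on $G_\oC$, the integral $\int
f(gk)\,{\rm d}k$ is holomorphic in $g$ and constant on $G_u$, hence constant.
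It follows that
$$
\phi_{g(\chi\otimes A)}=\int_{G_u}\chi(k)A^{gk}\,{\rm d}k\qquad(g\in G_\oC).
\eqno{(17)}
$$
Together with (7), this proves F1.

Take $\tau,\ell,\delta$ from Lemma 4, with $\cC$ a compact neighborhood of
$G_u$. Integrating over $G_u$ gives the bound in F2 and the properties F3 and
F4. The joining functions can be integrated because they are continuous in
the group variables, by Vitali's theorem. The function $k\mapsto e^{-\tau
H}A^ke^{-\tau H}$ is smooth in norm on $G_u$, so its Peter--Weyl series
converges absolutely. At $k=1$ this series is (15). The density in F2 follows,
since $e^{-\tau H}\cA(O_r)\Omega$ is dense.

Conversely, let a system of fields be given. Take $a=(0,\delta,0,0)$. The
vectors $\eta_v=e^{-\delta H}\phi_{b(i\pi/2)v}\Omega$ are dense by F2. We
apply Lemma 6 twice, with $\Xi=\Omega$ and $\beta=\pi/2$.

First we take the field $\phi_w$ at the point $2a$ and
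$Y(\theta)=\phi_{b(\theta-i\pi)v^*}$. This is allowed by F3. Since $b(2\pi
i)$ acts trivially on $V$, the result is
$$
\langle\eta_v,\eta_w\rangle=\langle\eta_{w^*},\eta_{v^*}\rangle .
$$
Hence $\eta_v\mapsto\eta_{v^*}$ extends to an antiunitary involution $I$.

Next let $B\in\cA(-W)$ be entire for the boosts, and take
$Y(\theta)=B_\theta$, the entire extension of $\alpha_{b(\theta)}(B)$. This
is allowed by F4. We obtain
$$
\langle e^{\pi K/2}B^*\Omega,\eta_v\rangle
=\langle\eta_{v^*},e^{\pi K/2}B\Omega\rangle,
$$
that is, $e^{\pi K/2}B^*\Omega=Ie^{\pi K/2}B\Omega$. Replacing $B$ by
$B_{-i\pi/2}$ and taking norms, we find $\|B^*\Omega\|=\|e^{\pi K}B\Omega\|$.
The entire elements are strongly$^*$ dense in $\cA(-W)$, so the vectors
$B\Omega$ form a core for its Tomita operator. They also form a dense
boost-invariant subspace, and hence a core for $e^{\pi K}$. The modular
operator of $\cA(-W)$ is therefore $e^{2\pi K}$. The rotation $\rot_3(\pi)$
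carries $-W$ to $W$ and $K$ to $-K$. Thus $\Delta=e^{-2\pi K}$, which
completes the proof.

\section{Recovery of the wedge algebras from the fields}

Although the fields (16) are nonlocal on the scale $r$, they retain the exact
localization in wedges.

{\bf Theorem 4}. {\it Assume the hypothesis of Theorem 3 and the
Bisognano--Wichmann property. Let $\phi_v$ be the fields $(16)$, and let
$a=(0,R,0,0)$ with $R/r$ larger than a universal constant. A bounded operator
$B$ belongs to $\cA(W)'$ if and only if each $\phi_v$ commutes at $a$ with all
the operators $\alpha_{b(u)}(B)$, $u\in\oR$, with a bound independent of
$u$.}

{\it Proof.} For $R\ge\delta$, necessity follows from F4. To prove
sufficiency, fix $\mu>0$ and put
$$
Y(\theta)=\sqrt{\mu/\pi}\int e^{-\mu(u-\theta)^2}\alpha_{b(u)}(B)\,{\rm d}u,
\qquad \Xi(\theta)=U(6iR\,b(\theta)e)\,\phi_{b(\theta)w}\Omega .
$$
These satisfy the hypotheses of Lemma 6 with $\beta=\pi/4$, because
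$6R\cos(\pi/4)>3R+\tau$. So $h_+(i\pi/4)=h_-(-i\pi/4)$ for every
$v=\chi\otimes A$.

Take $R/r$ so large that (6) applies to $\cC=b(\pm i\pi/4)G_u$ with $R/2$ in
place of $\tau$. By (17), both sides of the last equality are integrals of
$\chi(k)$ against continuous even functions of $k\in G_u$. Since $\chi\in
V_0$ is arbitrary, these functions coincide. Setting $k=1$, we see that the
equality remains true when $\phi_{b(\theta)v}$ is replaced by
$A^{b(\theta)}$ in (14). In the notation of Lemma 3, the functions (14) then
become
$$
\langle\Omega,Y(\theta)T_+(\theta)U(-2b(\theta)a)\,\Xi(\theta)\rangle,\qquad
\langle\Omega,T_-(\theta)Y(\theta)\,\Xi(\theta)\rangle .
$$
By that lemma, they are holomorphic near the upper and lower halves of the
segment, respectively, and continuous up to the real axis. For real $\theta$
they are constant. Consequently,
$$
\langle\Omega,Y(0)A(a)\,\Xi(0)\rangle=\langle\Omega,A(a)Y(0)\,\Xi(0)\rangle .
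$$

The vectors $\Xi(0)=e^{-6RH}\phi_w\Omega$ are dense. Hence
$[Y(0)^*,X]\Omega=0$ for all $X\in\cA(O_r+a)$. For $X,X'$ in this algebra we
get
$$
Y(0)^*XX'\Omega=XX'Y(0)^*\Omega=XY(0)^*X'\Omega .
$$
So $Y(0)$ commutes with $\cA(O_r+a)$. Letting $\mu\to\infty$, we find that
$B$ does too. The hypothesis on $B$ is boost invariant, so $B$ commutes with
the von Neumann algebra generated by all boosts of $\cA(O_r+a)$. By
Takesaki's theorem this algebra is $\cA(W)$, and the theorem is proved.

By covariance, the fields determine all wedge algebras. They therefore
determine the maximal net $O\mapsto\bigcap_{W_1\supset O}\cA(W_1)$, which is
the algebraic counterpart of a Borchers class.

\section{Concluding remarks}

For a net of observables in which the vacuum is cyclic for some double cone,
three properties have turned out to be equivalent: the Bisognano--Wichmann
property, the angular momentum bound, and the existence of finite-component
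fields with a fundamental length. No mass gap, additivity, split property, or
asymptotic completeness was used.

Theorem 2 also identifies what a violation of {\it PCT} or of the
spin-statistics relation costs in a local relativistic theory. For every
$\lambda>0$, some local operator must create a state whose angular momentum
distribution at bounded energy is not $O(e^{-\lambda|m|})$. In the examples
of~\cite{St,OT}, large angular momenta are supplied by the infinitely many
components of the field. By the theorem, every counterexample must have such
a supply.

The results have several limitations. The rate $\lambda$ in condition (b) may
be arbitrarily small, but our proof needs it to be independent of the
operator and of the energy. The operator $\Theta$ acts geometrically on the
wedge algebras, and hence on the maximal net, and we claim nothing for
smaller double cone algebras. The fields were constructed only for nets of
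observables. Their length can be made arbitrarily small when the vacuum is
cyclic for all double cones, but we do not assert that they are pointlike or
tempered. Finally, the passage from fields to the Bisognano--Wichmann
property uses the finiteness of this length. We do not know whether it
remains valid for fields that merely commute asymptotically with the net and
have the unrestricted growth allowed in~\cite{S}.

\end{document}
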